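\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\C}{\mathbf C}
\newcommand{\PP}{\mathbf P}
\newcommand{\HH}{\mathbf H}
\newcommand{\Li}{\mathrm{Li}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\EE}{\mathcal E}

\title[Pencils of bounded genus and hyperlogarithmic identities]{Pencils of bounded genus and the weight of\\ hyperlogarithmic functional identities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the weight of a two-variable hyperlogarithmic identity is bounded, polynomials in logarithms aside, in terms of the genus of the level curves of its arguments. The bound involves neither the number of terms nor the degrees of the arguments. In particular, for $n$ large with respect to $g$, inversion is the only functional equation of $\Li_n$ whose arguments have irreducible level curves of genus at most $g$. For pencils of rational curves we obtain a sharp statement: an antisymmetric identity has weight at most $6$, so the series of identities carried by del Pezzo surfaces cannot be continued by webs of conics on any other surface. Without a bound on the genus, the existence of identities in all weights remains open.
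\end{abstract}

\maketitle

\section{\bf Introduction}

All varieties are complex, and $X$ is a smooth projective surface. A \emph{pencil} on $X$ is a morphism $U:X\to B$ with connected fibers onto a smooth curve, and its \emph{genus} is that of its general fiber. Two pencils are \emph{distinct} if their general fibers differ.

\subsection{The five-term relation and its analogues in higher weight}
Modulo products of logarithms, the dilogarithm satisfies
$$
\Li_2(x)-\Li_2(y)-\Li_2\Big(\frac xy\Big)-\Li_2\Big(\frac{1-y}{1-x}\Big)+\Li_2\Big(\frac{x(1-y)}{y(1-x)}\Big)\equiv \mathrm{constant}.
$$
Two series of two-variable identities start from this one. The first concerns the classical polylogarithms $\Li_n$. Kummer \cite{Ku} reached $n=5$ and Gangl \cite{Ga} reached $n=7$. The second concerns antisymmetric hyperlogarithms evaluated on the conic bundles of a del Pezzo surface. It is due to Pirio \cite{Pi} up to weight $5$, and to Castravet and Pirio \cite{CP} in weight $6$.

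It is an old problem to decide whether identities of this kind exist in every weight (see \cite{Le,Za}). We answer it in the negative when the level curves of the arguments have bounded genus.

\subsection{Bounds for the weight}
By a \emph{hyperlogarithm} on a curve $B$ we mean a germ of a linear combination of iterated integrals of forms $d\log\varphi$, with $\varphi\in\C(B)^*$. Its \emph{weight} is the maximal length of these integrals. For $B=\PP^1$ this is the usual notion. We study the identities
\begin{equation}\label{Eq:Id}
\sum_{i=1}^N I_i(U_i)=0
\end{equation}
which hold near some point of $X$, where the $U_i:X\to B_i$ are pairwise distinct pencils and $I_i$ is a hyperlogarithm on $B_i$. By resolution of indeterminacies and Stein factorization, every hyperlogarithmic identity whose arguments are algebraic functions of two variables takes this form.

\begin{thm}\label{T:main}
For every $g\geq0$ there is an integer $w(g)$ with the following property. If all the pencils in \eqref{Eq:Id} have genus at most $g$, then each $I_i$ is the sum of a polynomial in logarithms and of a hyperlogarithm of weight less than $w(g)$.
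\end{thm}

\begin{thm}\label{T:sharp}
Assume that all the pencils in \eqref{Eq:Id} have genus $0$.
\begin{enumerate}
\item If the symbols of the $I_i$ are antisymmetric tensors, then the $I_i$ have weight at most $6$.
\item If every fiber of every $U_i$ has at most two components, then the $I_i$ have weight at most $6$, whatever their symbols.
\end{enumerate}
\end{thm}

By a \emph{functional equation} of $\Li_n$ on $X$ we mean a local identity expressing $\sum_jc_j\Li_n(f_j)$, with $c_j\in\C$ and $f_j\in\C(X)\setminus\C$, as a polynomial in functions $\Li_m(h)$ with $m<n$ and $h\in\C(X)$.

\begin{cor}\label{C:Li}
Consider a functional equation of $\Li_n$ in which the components of the general level curves of the $f_j$ have geometric genus at most $g$, and assume $n\geq w(g)$.
\begin{enumerate}
\item The equation splits into one-variable equations. That is, for each pencil $U$, the sum of the terms $c_j\Li_n(f_j)$ with $f_j$ a function of $U$ is a polynomial in hyperlogarithms of $U$ of weight less than $n$.
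\item If the general level curves of the $f_j$ are irreducible, then $\sum_jc_j[f_j]$ is a linear combination of inversion relations $[f]+(-1)^n[1/f]$.
\end{enumerate}
\end{cor}

Let us comment on these statements.
\begin{itemize}
\item The integer $w(g)$ does not depend on $X$, on $N$ or on the degrees of the arguments. It is effective, and the proof gives $w(0)\leq 32122$. We have not tried to optimize it.
\item Both parts of Theorem \ref{T:sharp} are sharp, by the weight $6$ identity of \cite{CP}. The second part applies to the blow-up of $\PP^2$ at any number of very general points, since this surface contains no smooth rational curve of self-intersection $\leq-2$.
\item We do not settle the problem for pencils of unbounded genus, and we say nothing about equations in a single variable.
\end{itemize}

\subsection{Context and motivations}

\subsubsection{Polylogarithmic identities}
In weight $2$, the equations with rational arguments follow from the five-term relation \cite{dJ}. General structural results can be found in \cite{Wo,Ru}. On the negative side, Wechsung \cite{We} showed that equations of the particular shape used by Kummer do not exist beyond weight $5$. This is the closest earlier result to Corollary \ref{C:Li} that we know of. Our bound is much larger, but no shape is prescribed. Already for $g=0$, the admissible arguments include all the coordinates of all the Cremona transformations.

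\subsubsection{Webs}
An identity \eqref{Eq:Id} is an abelian relation of the web defined by the $U_i$. Bol's bound on the rank \cite{PP} implies that a given web carries such identities in finitely many weights only, but it gives no control as $N$ grows. The same holds for the theorem of Fazoli and Pereira \cite{FP}, according to which abelian relations of webs on projective varieties are Liouvillian.

\subsubsection{The method}
As in \cite{Pi,CP}, we replace an identity by a relation between tensors of logarithmic forms, and we test this relation by taking residues along components of fibers. The main point is to show that boundedly many residues suffice to separate one well-chosen pencil from all the others. In genus $0$ we do this with a variant of the inequality of Noether and Castelnuovo for Cremona transformations \cite[Chap.\,7]{Do}. In positive genus we use the positivity of relative canonical classes.

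\subsection{Structure of the paper}
Section \ref{S:prelim} collects what we need about symbols, residues and fibered surfaces. The two theorems are proved in Section \ref{S:proofs}. Section \ref{S:misc} contains the proof of the corollary and some examples, and Section \ref{S:quest} a few questions.

\section{\bf Preliminary material: symbols and fibered surfaces}\label{S:prelim}

\subsection{Symbols}\label{SS:symbols}
Let $\HH$ be the complex vector space spanned by the forms $d\log f$ with $f\in\C(X)^*$, and let $\HH_i\subset\HH$ be spanned by those with $f\in U_i^*\C(B_i)^*$. These spaces do not change when $X$ is blown up.

Once a general base point is fixed, $I_i(U_i)$ is the iterated integral of a unique element of $\bigoplus_w\HH_i^{\otimes w}$, which we call its \emph{symbol}. Products of functions correspond to shuffle products of symbols. In particular, symmetric tensors correspond to polynomials in logarithms. Iterated integrals of closed forms with independent cohomology classes are linearly independent \cite{Ch}. Therefore \eqref{Eq:Id} yields, in each weight $w$, a relation
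\begin{equation}\label{Eq:Rel}
\sum_{i=1}^N\omega_i=0\ \text{ in }\HH^{\otimes w},\qquad\omega_i\in\HH_i^{\otimes w},
\end{equation}
where $\omega_i$ is the weight $w$ part of the symbol of $I_i(U_i)$. See \cite[\S2.1]{Pi} for this reduction.

\subsection{Residues and separation}\label{SS:sep}
Write $F_i$ for the class of a fiber of $U_i$. For $i\neq j$ one has $F_i\cdot F_j\geq1$. Each irreducible curve $E\subset X$ gives a linear form $\res_E$ on $\HH$. We call $E$ \emph{horizontal} for $U_i$ if $F_i\cdot E>0$. In that case $\res_E$ vanishes on $\HH_i$.

We single out the pencil $U_1$ and set $B=B_1$ and $F=F_1$. If $E$ is a component, of multiplicity $n_E$, of the fiber of $U_1$ over $b\in B$, we put
$$\ell_E=\res_E/n_E .$$
On $\HH_1$ this form is the residue $\res_b$ at $b$.

A \emph{word} is a tuple $\beta=(b_1,\dots,b_w)\in B^w$. Its \emph{content} is the function $k:B\to\mathbf N$ which counts the occurrences of each letter. For $\omega\in\HH_1^{\otimes w}$ put $\omega(\beta)=(\res_{b_1}\otimes\dots\otimes\res_{b_w})(\omega)$. The \emph{support} of $\omega$ is the finite set of words with $\omega(\beta)\neq0$. It is not empty if $\omega\neq0$. The residues of a form on $B$ add up to zero, whence the following \emph{exchange property}:
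\begin{quote}
\it in a word of the support, any given letter can be replaced by some different letter without leaving the support.
\end{quote}

We say that a content $k$ is \emph{separating} if there are homogeneous polynomial functions $P_b$ on $\HH$, of degree $k(b)$, such that
\begin{itemize}
\item $P_b=\res_b^{\,k(b)}$ on $\HH_1$, for every $b$;
\item for every $i\neq1$, at least one of the $P_b$ vanishes identically on $\HH_i$.
\end{itemize}
If $k$ is separating, so is every $k'\geq k$, as one sees by multiplying the $P_b$ by forms $\ell_E$. Taking products of forms $\ell_E$ gives the following criterion:
\begin{equation}\label{Eq:crit}
\parbox{0.86\textwidth}{\it if $E_1,\dots,E_r$ are components of fibers of $U_1$, lying over $b_1,\dots,b_r$, and if for each $i\neq1$ one of them is horizontal for $U_i$, then the content of $(b_1,\dots,b_r)$ is separating.}
\end{equation}

\begin{lem}\label{L:sep}
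In a relation \eqref{Eq:Rel}, no word of the support of $\omega_1$ has a separating content.
\end{lem}

\begin{proof}
Let $\beta$ have a separating content. For each $b$, apply the polarization of $P_b$ to the positions where $\beta$ has the letter $b$. The resulting linear form on $\HH^{\otimes w}$ vanishes on $\HH_i^{\otimes w}$ for $i\neq1$ and takes the value $\omega_1(\beta)$ on $\omega_1$. Hence $\omega_1(\beta)=0$.
\end{proof}

\subsection{Facts about fibered surfaces}\label{SS:facts}
The following facts are standard. A general reference is \cite[Chap.\,III and V]{BHPV}.

\begin{enumerate}
\item[{\bf (a).}] A birational morphism $X\to Y$ of smooth surfaces is a sequence of blow-ups of points $p$, possibly infinitely near. The total transforms $\EE_p$ of the exceptional curves are pairwise orthogonal, $\EE_p^2=-1$, and $K_X=K_Y+\sum\EE_p$. A nef class is written $D=D_Y-\sum\mu_p\EE_p$ with $D_Y$ nef and $\mu_p=D\cdot\EE_p\geq0$. One has $\mu_{p'}\leq\mu_p$ if $p'$ is infinitely near to $p$.

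\item[{\bf (b).}] Let $W$ and $\Gamma$ be nef classes on a fibered surface, of degrees $a>0$ and $t>0$ on a fiber. The Hodge index theorem gives $(W/a-\Gamma/t)^2\leq0$, hence $W\cdot\Gamma\geq t\,W^2/(2a)$.

\item[{\bf (c).}] Let $Y\to B$ be relatively minimal of genus $\gamma\geq1$. Then $K_{Y/B}$ is nef. Let $e_b$ be the Euler characteristic of the fiber over $b$ minus that of a smooth fiber. This fiber has at most $e_b+1$ components. If it is singular then $e_b\geq1$, unless it is a multiple of a smooth elliptic curve.

\item[{\bf (d).}] In {\bf (c)}, if $\gamma\geq2$, the slope inequality \cite{Xi} and Noether's formula give $\sum e_b\leq5K_{Y/B}^2$. If $\gamma=1$ and the fiber over $b$ has multiplicity $r_b$, Kodaira's formula gives
$$K_{Y/B}\equiv\Big(\sum_b\frac{e_b}{12}+\sum_b\Big(1-\frac1{r_b}\Big)\Big)F .$$

\item[{\bf (e).}] If $\gamma\geq2$, the relatively minimal model becomes semistable after the Galois base change which makes the $3$-torsion of the Jacobian rational \cite{DM}. This base change has degree at most $3^{4\gamma^2}$. If $\gamma=1$, it is enough to make a base change with ramification index $12r_b$ over each singular value $b$. A compositum of Kummer covers provides one which is Galois.
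\end{enumerate}

\section{\bf Main section: proofs}\label{S:proofs}

The geometric content of Theorem \ref{T:main} is the following statement.

\begin{prop}\label{P:sep}
For every $g\geq0$ there are integers $s=s(g)$ and $M=M(g)$ with the following property. Any family of at least two distinct pencils of genus at most $g$ can be numbered in such a way that a content $k$ is separating in each of these two cases:
\begin{enumerate}
\item[{\rm (i)}] $k$ is nonzero at $s$ points or more;
\item[{\rm (ii)}] there are three distinct points with $k(b)\geq M$, $k(b')\geq M$ and $k(b'')\geq1$.
\end{enumerate}
One can take $s(0)=8$ and $M(0)=4015$.
\end{prop}

We prove it in \S\ref{SS:zero} when all the pencils have genus $0$, and in \S\ref{SS:pos} otherwise. For $g\geq1$, the constants are the maxima of those found in the two cases. Throughout, $U'$ denotes one of the $U_i$ with $i\neq1$. We write $F'$, $\HH'$ and $g'$ for its fiber class, its space of forms and its genus, and we set $t=F\cdot F'$. For every $b\in B$, summing over the components of the fiber gives
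\begin{equation}\label{Eq:t}
\sum_{E\text{ over }b}n_E\,(F'\cdot E)=t .
\end{equation}

\subsection{Pencils of genus zero}\label{SS:zero}
The fibers of $U'$ dominate $B$, so $B=\PP^1$. Fix an ample class $\Theta$ on $X$, and number the pencils so that $d=\Theta\cdot F_1$ is the largest of the $\Theta\cdot F_i$.

\subsubsection{An inequality of Noether type}
In a reducible fiber one has $\sum n_E(-K_X\cdot E)=2$. Moreover $-K_X\cdot E\leq1$, with equality exactly for the $(-1)$-curves. These curves thus have total multiplicity at least $2$, and one of them has $\Theta$-degree at most $d/2$. Contract it, push $\Theta$ forward, and repeat. We obtain a morphism $X\to Y$ over $B$ onto a Hirzebruch surface.

Put $\xi=-\frac12K_Y-F$, so that $\xi\cdot F=1$ and $\xi^2=0$. Then
$$
\frac\Theta d=\xi+\theta F-\sum_pm_p\EE_p,\qquad
\frac{F'}t=\xi+\theta'F-\sum_p\nu_p\EE_p,\qquad
K_X=-2\xi-2F+\sum_p\EE_p
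$$
for some rational numbers $\theta,\theta'$, with $\nu_p\geq0$ and, by construction, $0\leq m_p\leq\frac12$. The relations $\Theta^2>0$, $K_X\cdot F'=-2$ and $\Theta\cdot F'\leq d$ read respectively
$$
\theta>\frac12\sum m_p^2,\qquad
\frac1t=1+\theta'-\frac12\sum\nu_p,\qquad
\theta+\theta'-\sum m_p\nu_p\leq\frac1t .
$$
Combining them, we get
\begin{equation}\label{Eq:Noether}
\sum_p\Big(\frac{m_p^2}2+\Big(\frac12-m_p\Big)\nu_p\Big)<1 .
\end{equation}
Every term of this sum is nonnegative.

For a component $E$ over $b$, let $u_p(E)$ be its coefficient in $\EE_p$. Put $\nu_p(E)=u_p(E)/n_E$, and define the \emph{cost} of $E$ by
\begin{equation}\label{Eq:cost}
\begin{aligned}
c(E)&=\sum_{p\text{ over }b}\Big(\frac{m_p^2}2+\Big(\frac12-m_p\Big)\nu_p(E)\Big)\\
&=\frac12\sum_{p\text{ over }b}\Big(\big(m_p-\nu_p(E)\big)^2+\nu_p(E)\big(1-\nu_p(E)\big)\Big).
\end{aligned}
\end{equation}
It does not depend on $U'$. By \eqref{Eq:t}, the numbers $\lambda_E=n_E(F'\cdot E)/t$ add up to $1$ in each fiber, and $\nu_p=\sum_E\lambda_E\nu_p(E)$. Therefore
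\begin{equation}\label{Eq:avg}
\parbox{0.86\textwidth}{\it the contribution to \eqref{Eq:Noether} of the points over $b$ is a weighted average of the costs of the components over $b$ which are horizontal for $U'$.}
\end{equation}

\subsubsection{Few components are cheap}
Let $C_b$ be the strict transform of the fiber of $Y$ over $b$. Let $m_b$ be the largest of the $m_p$ with $p$ over $b$, or $0$ if there is no such point.

\begin{lem}\label{L:cost}
{\rm 1.} Every component $E\neq C_b$ over $b$ satisfies $c(E)\geq\frac12(1-m_b)^2\geq\frac18$.

{\rm 2.} At most $4015$ components over $b$ satisfy $c(E)<\frac7{16}$.
\end{lem}

\begin{proof}
1. The fiber over $b$ is $C_b+\sum\EE_p$, where $p$ runs over the points lying on the successive strict transforms of the fiber of $Y$. Comparing the coefficients of $E$, we see that the corresponding $\nu_p(E)$ add up to $1$. Hence $c(E)\geq\frac12m_b^2+\frac12-m_b$.

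2. Let $E\neq C_b$. The points with $u_p(E)\neq0$ form the chain of infinitely near points whose blow-ups produce $E$. Call a point \emph{free} if it lies on only one component of the fiber when it is blown up. The first point of the chain is free. Let $q$ be its last free point, and let $G$ be the component through $q$.

The later points of the chain are nodes of the fiber. So, in coordinates $(z,z')$ at $q$ with $G=\{z=0\}$, the valuation $\mathrm{ord}_E$ is monomial, with coprime weights $a\geq a'\geq1$. The triple $(q,a,a')$ determines $E$. We have $n_E=a\,n_G$, and $\nu_p(E)=\nu_p(G)$ for the points preceding $q$. For the remaining points $p\geq q$, the $u_p(E)$ are given by Euclid's algorithm for $(a,a')$. Thus $\sum_{p\geq q}u_p(E)=a+a'-1$ and $\sum_{p\geq q}u_p(E)^2=aa'$. It follows that $\sum_{p\geq q}\nu_p(E)\geq1/n_G$ and that
$$
\sum_{p\geq q}\nu_p(E)\big(1-\nu_p(E)\big)=\frac1{n_G}-\frac1{n_E}+\frac{a'}{n_E}\Big(1-\frac1{n_G}\Big)\geq\frac1{n_G}-\frac1{n_E}.
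$$
By induction on the length of the chain, starting from $C_b$, we obtain
\begin{equation}\label{Eq:skew}
\sum_p\nu_p(E)\big(1-\nu_p(E)\big)\geq1-\frac1{n_E}
\end{equation}
for every component $E$.

If $n_E\geq8$, then \eqref{Eq:cost} and \eqref{Eq:skew} give $c(E)\geq\frac7{16}$. If $m_q\leq\frac1{16}$, then $m_p\leq\frac1{16}$ for all $p\geq q$. We then use the second form of \eqref{Eq:cost} for the points preceding $q$, together with \eqref{Eq:skew} for $G$, and the first form for the other points. This gives
$$c(E)\geq\frac12\Big(1-\frac1{n_G}\Big)+\frac7{16}\cdot\frac1{n_G}\geq\frac7{16}.$$
So $c(E)<\frac7{16}$ forces $a\leq7$ and $m_q>\frac1{16}$. It also forces $\sum_{p\text{ over }b}m_p^2<\frac78$, which leaves at most $223$ possibilities for $q$. There are $18$ possible pairs $(a,a')$. Counting $C_b$ as well, we find at most $1+223\cdot18=4015$ components.
\end{proof}

\subsubsection{Proof of Proposition \ref{P:sep} in genus zero}
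(i) Take the curves $C_b$ over eight distinct points. If none of them were horizontal for $U'$, then by \eqref{Eq:avg} and Lemma \ref{L:cost} the sum in \eqref{Eq:Noether} would be at least $8\cdot\frac18=1$. So \eqref{Eq:crit} applies.

(ii) Take $C_{b''}$ and all the components of cost less than $\frac7{16}$ over $b$ and $b'$. If none of them were horizontal for $U'$, the sum would be at least $\frac18+\frac7{16}+\frac7{16}=1$. So \eqref{Eq:crit} applies again. \qed

\subsection{Pencils of positive genus}\label{SS:pos}
We now take for $U_1$ any pencil of the family of genus $\gamma\geq1$. After blowing up, we may assume that its fibers have simple normal crossing supports. Let $Y\to B$ be its relatively minimal model. In this subsection, \emph{bounded} means bounded in terms of $g$ only.

\subsubsection{The singular fibers are bounded}\label{SSS:bounded}
Write $F'=F'_Y-\sum\mu_p\EE_p$. By adjunction,
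\begin{equation}\label{Eq:adj}
K_{Y/B}\cdot F'_Y+\sum_p\mu_p=K_{X/B}\cdot F'\leq2g'-2+2t\leq2gt ,
\end{equation}
and all the terms on the left are nonnegative. If $\gamma\geq2$, then \S\ref{SS:facts}{\bf (b)} gives $K_{Y/B}^2\leq8g^2$, so $\sum e_b\leq40g^2$. If $\gamma=1$, then $\sum e_b\leq24g$ and there are at most $4g$ multiple fibers. In both cases $Y$ has at most $44g^2$ singular fibers, and each of them has boundedly many components.

The support of a fiber of $Y$ is connected and has arithmetic genus at most $\gamma$. The sum of the $\delta$-invariants of its singular points is therefore bounded. Consequently, a bounded number of blow-ups turns it into a simple normal crossing divisor.

We can already prove (i), with $s=44g^2+2g+1$. Among $s$ points of $B$, at least $2g+1$ carry smooth fibers of $Y$. If the strict transform of such a fiber is not horizontal for $U'$, then the $\mu_p$ over it add up to at least $t$. By \eqref{Eq:adj}, this cannot happen for $2g+1$ fibers, and \eqref{Eq:crit} applies.

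We turn to (ii), and fix $b,b',b''$. Let $Z$ be the surface between $X$ and $Y$ which is the minimal simple normal crossing resolution of $Y$ over $b$ and $b'$, and which coincides with $X$ elsewhere. Its fibers over $b$ and $b'$ have at most $c$ components and at most $c$ nodes, for a bounded integer $c\geq2$. A component of $X$ over $b$ or $b'$ is called \emph{toric} if it is present on $Z$, or is obtained from $Z$ by blowing up nodes only. We set
$$\varepsilon=\frac1{4g\cdot3^{4g^2}},\qquad T=\frac{4g}\varepsilon,$$
and we treat separately the pencils with $t>T$ and those with $t\leq T$.

\subsubsection{The pencils with $t>T$}
Let $\mathcal S$ be the set of toric components with $n_E<4/\varepsilon$. It has bounded cardinality. Indeed, a toric component over a node is determined by two coprime weights whose sum is at most $n_E$.

\begin{lem}\label{L:far}
There is a component $E''$ over $b''$ such that, for every $U'$ with $t>T$, some element of $\mathcal S\cup\{E''\}$ is horizontal for $U'$.
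\end{lem}

\begin{proof}
For a fibered surface $V$ whose fibers have normal crossing supports, let $L_V$ be the relative canonical class minus $\sum_E(n_E-1)E$, the sum being over all the components of fibers. This is the relative logarithmic canonical class. We have
$$L_X=L_Z+\sum_E\alpha(E)\,E ,$$
where $E$ runs over the components over $b$ and $b'$. The log discrepancies $\alpha(E)$ are nonnegative integers, and they vanish exactly for the toric components.

Let $\tilde B\to B$ be a Galois base change as in \S\ref{SS:facts}{\bf (e)}. Denote by $e$ its degree and by $\tilde Y\to\tilde B$ the semistable model. Choose a model $\tilde Z$ with normal crossing fibers and with morphisms $\psi:\tilde Z\to Z$ and $\tilde Z\to\tilde Y$. Let $W$ be the pull-back to $\tilde Z$ of the nef class $K_{\tilde Y/\tilde B}$. Then $L_{\tilde Z}=W+\sum\tilde\alpha(\tilde E)\tilde E$, where the log discrepancies $\tilde\alpha(\tilde E)$ are again nonnegative integers. By the logarithmic ramification formula, $L_{\tilde Z}-\psi^*L_Z$ is contracted by $\psi$. Pushing forward, we obtain
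$$L_Z\equiv\Lambda+\sum_Ea(E)\,E,\qquad\Lambda=\frac1e\,\psi_*W,\qquad a(E)\geq0,$$
and $\Lambda$ is nef.

We now intersect $K_{X/B}=L_X+\sum(n_E-1)E$ with the nef class $F'$. We use \eqref{Eq:t} over $b$ and $b'$, and the first inequality of \eqref{Eq:adj}. After dropping nonnegative terms, we find
\begin{equation}\label{Eq:log}
2g-2\ \geq\ \Lambda\cdot F'+\sum_{E\text{ over }b''}\big(n_E-1+a(E)\big)(F'\cdot E)-\sum_{E\text{ toric}}F'\cdot E .
\end{equation}
We claim that, for a suitable $E''$, the first two terms on the right add up to at least $\varepsilon t$ whenever $F'\cdot E''=0$.

Suppose first that the fibers of $\tilde Y$ above $b''$ are singular. If $\gamma\geq2$, then $W^2\geq1$ by \S\ref{SS:facts}{\bf (d)}, and \S\ref{SS:facts}{\bf (b)} gives $\Lambda\cdot F'\geq t/(4(\gamma-1)e)\geq\varepsilon t$. If $\gamma=1$, the modular invariant $j:B\to\PP^1$ is not constant, and $\Lambda\cdot F'=t\deg(j)/12\geq\varepsilon t$. In both cases any $E''$ will do.

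Suppose now that these fibers are smooth. They are then the only divisors above $b''$ with $\tilde\alpha=0$. Being Galois conjugate, they dominate at most one component of $Z$. Take this component for $E''$ if it exists, and any component over $b''$ otherwise. Let $E\neq E''$ lie over $b''$. If $n_E\geq2$, then $n_E-1\geq\varepsilon n_E$. If $n_E=1$, we use that $\tilde\alpha\geq1$ on all the divisors dominating $E$. This shows that $a(E)$ is at least the inverse of the ramification index of $\tilde B$ over $b''$. That index is at most $3^{4\gamma^2}$ if $\gamma\geq2$. If $\gamma=1$ it can be taken to be at most $12$, because $n_E=1$ forces $r_{b''}=1$. Thus $n_E-1+a(E)\geq\varepsilon n_E$ in all cases, and the claim follows from \eqref{Eq:t}.

Finally, assume that no element of $\mathcal S\cup\{E''\}$ is horizontal for $U'$. By \eqref{Eq:t}, the last sum in \eqref{Eq:log} is at most $2t\cdot\varepsilon/4$. Hence $2g-2\geq\varepsilon t/2$, and $t\leq T$.
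\end{proof}

\subsubsection{The pencils with $t\leq T$}
These pencils can have their base points anywhere on the fiber, so a bounded list of components need not detect them. We combine the residues along all the components at once, by means of elementary symmetric functions.

\begin{lem}\label{L:near}
There is a homogeneous polynomial $Q$ on $\HH$, of bounded degree, which is a power of $\res_b$ on $\HH_1$ and which vanishes on $\HH'$ whenever $t\leq T$.
\end{lem}

\begin{proof}
Let $E$ be a component over $b$. Consider the first model of the sequence of blow-ups $X\to Z$ on which $E$ is present. Let $\mathcal P(E)$ be the set of points of $E$, on that model, which are blown up later. For $p\in\mathcal P(E)$, let $E_p$ be the component created by blowing up $p$.

Put $\kappa=c+2T$, $D_0=1$ and $D_{r+1}=1+\kappa D_r$. We define polynomials $Q_{E,r}$ of degree $D_r$ by $Q_{E,0}=\ell_E$ and
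$$
Q_{E,r+1}=\ell_E\sum_{k=0}^{\kappa}\ell_E^{(\kappa-k)D_r}\,\sigma_k\Big(\big(Q_{E_p,r}-\ell_E^{D_r}\big)_{p\in\mathcal P(E)}\Big),
$$
where $\sigma_k$ is the $k$-th elementary symmetric function. By induction, $Q_{E,r}$ restricts to $\ell^{D_r}$ on any subspace of $\HH$ on which all the forms $\ell_{E'}$ that it involves are equal to the same form $\ell$. In particular $Q_{E,r}=\res_b^{D_r}$ on $\HH_1$.

Fix $U'$ with $t\leq T$. We show by induction on $r$ that $Q_{E,r}$ vanishes on $\HH'$ if a component horizontal for $U'$ can be reached from $E$ in at most $r$ steps $E\mapsto E_p$. This is clear if $E$ itself is horizontal, since $\ell_E$ divides $Q_{E,r}$. Otherwise $E$ lies in a member of the pencil $U'$. Call $p\in\mathcal P(E)$ \emph{special} if one of the following holds:
\begin{itemize}
\item $p$ is a node of the fiber of $U_1$;
\item $p$ is a base point of $U'$;
\item $p$ is not such a node, and it lies on another component of that member of $U'$.
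\end{itemize}
There are at most $c$ points of the first kind. There are at most $t$ of each of the other two kinds, because $F\cdot F'=t$. So the number $k$ of special points is at most $\kappa$.

Near a point $p$ which is not special, both $U_1$ and $U'$ are morphisms, and their fibers through $p$ are multiples of $E$. Then $\ell_{E'}=\ell_E$ on $\HH'$ for every component $E'$ above $p$, and $Q_{E_p,r}-\ell_E^{D_r}$ vanishes on $\HH'$. It follows that
$$Q_{E,r+1}=\ell_E^{1+(\kappa-k)D_r}\prod_{p\text{ special}}Q_{E_p,r}\qquad\text{on }\HH'.$$
A point above which lies a horizontal component is a base point, hence is special. This completes the induction.

By \eqref{Eq:t}, some component over $b$ is horizontal for $U'$. Each point of the chain which produces it has $\mu_p\geq1$, so this chain has length at most $R=2gT$ by \eqref{Eq:adj}. We can therefore take $Q=\prod_EQ_{E,R}$, where $E$ runs over the components of the fiber of $Z$ over $b$.
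\end{proof}

\subsubsection{End of the proof of Proposition \ref{P:sep}}
Set
$$
P_b=Q\prod_{E\in\mathcal S\text{ over }b}\ell_E,\qquad
P_{b'}=\prod_{E\in\mathcal S\text{ over }b'}\ell_E,\qquad
P_{b''}=\ell_{E''}.
$$
By Lemmas \ref{L:far} and \ref{L:near}, for each $i\neq1$ one of these polynomials vanishes on $\HH_i$. The first two have bounded degree and the third is linear. This proves (ii). \qed

\subsection{Proof of Theorem \ref{T:main}}
By \S\ref{SS:symbols}, it suffices to prove the following statement.

\begin{prop}\label{P:sym}
Put $w(g)=s(g)M(g)+2$. In a relation \eqref{Eq:Rel} of weight $w\geq w(g)$ between pencils of genus at most $g$, every $\omega_i$ is a symmetric tensor.
\end{prop}

\begin{proof}
Suppose not. Apply $1-\tau$ to the relation for a suitable transposition $\tau$, permute the positions, and discard the terms which vanish. We obtain a relation with at least two terms, all of them nonzero and antisymmetric in the first two positions. Number the pencils as in Proposition \ref{P:sep}.

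Among the words $(b_1,b_2,\beta)$ of the support of $\omega_1$, with $\beta\in B^{w-2}$, choose one for which $\sum_xk(x)^2$ is minimal, where $k$ is the content of $\beta$. Let $b$ be a most frequent letter of $\beta$. If $k(b)\leq M$, then $\beta$ has at least $(w-2)/M\geq s$ distinct letters. This contradicts Lemma \ref{L:sep}, by case (i) of Proposition \ref{P:sep}.

Hence $k(b)>M$. By the exchange property, one occurrence of $b$ in $\beta$ can be replaced by a letter $b'\neq b$. This changes $\sum k(x)^2$ by $2(k(b')-k(b)+1)$. By minimality, $k(b')\geq k(b)-1\geq M$.

The matrix $\big(\omega_1(x,y,\beta)\big)_{x,y\in B}$ is nonzero and antisymmetric, and its rows add up to zero. It is thus not supported on $\{b,b'\}^2$. So the support of $\omega_1$ contains a word $(b'',y,\beta)$ with $b''\notin\{b,b'\}$. Its content is separating by case (ii), which again contradicts Lemma \ref{L:sep}.
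\end{proof}

\subsection{Proof of Theorem \ref{T:sharp}}
Suppose that \eqref{Eq:Rel} holds with $w\geq7$ and with all the $\omega_i$ nonzero. We number the pencils and use the notation as in \S\ref{SS:zero}.

Under either hypothesis, every word of the support of $\omega_1$ has pairwise distinct letters. This is obvious if $\omega_1$ is antisymmetric. If the fibers have at most two components, then by \eqref{Eq:t} the components of any one fiber satisfy \eqref{Eq:crit}. A content with $k(b)\geq2$ is then separating, and Lemma \ref{L:sep} applies.

Choose a word $(b_1,\dots,b_w)$ of the support for which $m_{b_1}+\dots+m_{b_7}$ is minimal. Let $m$ be the largest of these seven numbers, say $m=m_{b_7}$. The exchange property replaces $b_7$ by a letter $b_*$, which differs from $b_1,\dots,b_7$. By minimality, $m_{b_*}\geq m$.

Assume that none of $C_{b_1},\dots,C_{b_7}$ is horizontal for $U'$. By \eqref{Eq:avg} and Lemma \ref{L:cost}, each of these seven fibers contributes at least $\frac12(1-m)^2$ to \eqref{Eq:Noether}. The fiber over $b_*$ contributes at least $\frac12m^2$. Hence
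$$\tfrac72(1-m)^2+\tfrac12m^2<1 .$$
This is impossible, because the left-hand side decreases on $[0,\frac12]$ and equals $1$ at $m=\frac12$. So the chosen word has a separating content by \eqref{Eq:crit}, which contradicts Lemma \ref{L:sep}. \qed

\section{\bf Miscellaneous}\label{S:misc}

\subsection{Classical polylogarithms: proof of Corollary \ref{C:Li}}
Blow up $X$ so that the $f_j$ become morphisms, and group them according to the pencils $U_i$ through which they factor. The weight $n$ part of the symbol of $\Li_n(f)$ is
$$-(d\log f)^{\otimes(n-1)}\otimes d\log(1-f).$$
Let $\omega_i\in\HH_i^{\otimes n}$ be the contribution of the $i$-th group. The functional equation says that $\sum\omega_i$ is a linear combination of nontrivial shuffle products.

There is an idempotent $\pi\in\mathbf Q[\mathfrak S_n]$ whose kernel on $V^{\otimes n}$ is the span of these products, for every vector space $V$; see \cite[Chap.\,3]{Re}. Thus $\sum\pi(\omega_i)=0$, and each $\pi(\omega_i)$ is symmetric by Proposition \ref{P:sym}. Symmetric tensors are combinations of shuffle products, so $\pi(\omega_i)=\pi^2(\omega_i)=0$. This proves the first assertion.

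Under the hypothesis of the second assertion, the arguments in one group are M\"obius functions of one coordinate on $\PP^1$. Let $f$ be one of them, taking the values $0,\infty,1$ at the points $x,y,z$. The Lie polynomial
$$(\mathrm{ad}\,\res_x)^{n-3}(\mathrm{ad}\,\res_y)^{2}(\res_z)$$
is a linear form on $\HH_i^{\otimes n}$ which vanishes on shuffle products, hence on $\omega_i$. Since $n\geq5$, each of its words contains $x$ and $y$ at least twice, and $z$ once. Among M\"obius functions, only $f$ and $1/f$ have such words in the support of their symbols. The form takes the values $-1$ and $(-1)^n$ on these two symbols. So the coefficient of $[1/f]$ is $(-1)^n$ times that of $[f]$. \qed

\subsection{The exceptions are necessary}
The functions $xy^i$ define distinct pencils of genus $0$, and for every $w$ one has
$$\sum_{i=0}^{w+1}(-1)^i\binom{w+1}i\log^w(xy^i)=0 .$$
Polynomials in logarithms must therefore be allowed in Theorem \ref{T:main}. The same example shows that the hypothesis on the fibers cannot be removed from the second part of Theorem \ref{T:sharp}. Likewise, the distribution relations $\Li_n(f^m)=m^{n-1}\sum_{\zeta^m=1}\Li_n(\zeta f)$ show that irreducibility is needed in the second part of Corollary \ref{C:Li}.

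\section{\bf Questions and perspectives}\label{S:quest}

\subsection{The optimal bound}
By \cite{CP}, the best constant in Theorem \ref{T:main} satisfies $w(0)\geq7$. What is its exact value? For large $g$ our bound grows very fast, because of Lemma \ref{L:near}. Can $w(g)$ be taken polynomial in $g$?

\subsection{Generators}
For $w\leq6$, is every antisymmetric identity of weight $w$ between pencils of genus $0$ a linear combination of the identities of \cite{Pi,CP}, of their degenerations and of their Cremona transforms?

\subsection{Unbounded genus}
If $\Li_n$ has genuinely two-variable functional equations for infinitely many $n$, then by Corollary \ref{C:Li} the largest genus of the level curves of their arguments tends to infinity with $n$. We do not know whether such equations exist.

\end{document}
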